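\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\qed}{\hfill $\square$\vskip .2cm}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\Pr{\mathbb P}
\def\F{\mathfrak F}
\def\L{\mathcal L}
\def\T{\mathcal T}
\def\E{\mathcal E}
\def\G{\mathcal G}
\def\U{\mathcal U}
\def\f{\mathfrak f}
\def\g{\mathfrak g}
\def\h{\mathfrak h}
\def\<{\langle}
\def\>{\rangle}

\begin{document}
\title{An invariance principle for a tagged particle in $d\leq 2$
asymmetric simple exclusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The equilibrium scaling limit of a tagged particle in finite-range simple
exclusion has been known except when the jump rate has a drift and either
$d=2$, or $d=1$ and the rate is not nearest-neighbor. In these cases
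Sethuraman proved diffusive variance bounds, and conjectured that the
variance is asymptotically linear and that an invariance principle holds.

We prove both conjectures, at every density, with a non-degenerate limit.
They follow from a stronger fact, valid also in $d\geq 3$: the increments
of the tagged particle, together with the environment near it, are strongly
mixing at a stretched exponential rate. The main tool is a weighted $L^2$
estimate which confines a second-class particle near its characteristic.
\end{abstract}

\noindent{\sl AMS subject classifications}: Primary 60K35; secondary 60F17.

\section{Introduction and Results}

The problem of describing one distinguished particle in an exclusion
process goes back to Spitzer \cite{Spitzer}. For finite-range
translation-invariant rates $p$ on $\Z^d$, in equilibrium, the law of large
numbers is due to Saada \cite{Saada}. Brownian limits were obtained by
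Kipnis and Varadhan \cite{KV} for symmetric $p$, by Varadhan \cite{Var} for
mean-zero $p$, and by Sethuraman, Varadhan and Yau \cite{SVY} for $p$ with
a drift in $d\geq3$. The nearest-neighbor model in $d=1$, where particles
keep their order, stands apart. Its limit is Brownian when there is a drift
\cite{Kipnis}, \cite{FF96}, and fractional Brownian otherwise
\cite{Arratia}, \cite{PS}.

This leaves rates with a drift in $d=2$, and non-nearest-neighbor rates
with a drift in $d=1$. For these, Sethuraman \cite{S} showed that the
variance $V(t)$ of the tagged position is $O(t)$, and gave a matching lower
bound on its Laplace transform. He conjectured that $V(t)/t$ converges and
that an invariance principle holds (see (1.3) in \cite{S}). To our
knowledge his bounds have remained the best results; see the accounts in
\cite{Zhao} and in section 10.5 of \cite{Snotes}. The aim of this article
is to prove the conjectures.

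Our method does not use $H_{-1}$ norms. It rests on a difference of speeds.
If $m$ is the drift of $p$ and $\rho$ is the density, the tagged particle
has velocity $(1-\rho)m$, while a perturbation of the configuration has
velocity $(1-2\rho)m$. So the future of the tagged particle should depend
only on the sites ahead of it, and its past only on the sites behind it.
These two regions overlap in a bounded window, where a Poincar\'e
inequality applies. Transport along characteristics is a familiar idea in
the nearest-neighbor model, notably from Ferrari and Fontes \cite{FF94},
and a difference of speeds also underlies work on random walks driven by
exclusion, such as \cite{HS}.

We now define the model, mostly in the notation of \cite{S}. Let
$p:\Z^d\to[0,\infty)$ satisfy $p(0)=0$ and $p(j)=0$ for $|j|>R$, where
$R\geq1$ is an integer and $|\cdot|$ is the Euclidean norm. Put
$$s(j)=\frac{p(j)+p(-j)}2,\qquad a(j)=\frac{p(j)-p(-j)}2,\qquad
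m=\sum_j jp(j).$$
We assume throughout that $s$ is irreducible, that is, its support
generates $\Z^d$. The exclusion process $\eta(t)\in\{0,1\}^{\Z^d}$ has
semigroup $T_t$ and generator
$$Lf(\eta)=\sum_{x,y}p(y-x)\eta_x(1-\eta_y)\nabla_{x,y}f(\eta),\qquad
\nabla_{x,y}f(\eta)=f(\eta^{x,y})-f(\eta),$$
where $\eta^{x,y}$ is $\eta$ with the values at $x$ and $y$ exchanged. It
can be built from independent Poisson clocks, one of rate $p(y-x)$ for each
ordered pair $(x,y)$. Running several initial configurations with the same
clocks gives the basic coupling.

Tag a particle which starts at the origin, let $x(t)$ be its position, and
let $\zeta_z(t)=\eta_{x(t)+z}(t)$ for $z\neq0$. The reference process
$\zeta(t)$ is Markov, with semigroup $\T_t$ and generator
$$\L f(\zeta)=\sum_{x,y\neq0}p(y-x)\zeta_x(1-\zeta_y)\nabla_{x,y}f(\zeta)
+\sum_jp(j)(1-\zeta_j)[f(\tau_j\zeta)-f(\zeta)].$$
Here $\tau_j\zeta$ is the configuration seen after the tagged particle
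jumps by $j$.

Fix $0<\rho<1$. The Bernoulli product measures of density $\rho$ on $\Z^d$
and on $\Z^d\setminus\{0\}$, denoted $P_\rho$ and $Q_\rho$, are invariant
for $L$ and $\L$ respectively. Local functions are a core for each
generator in $L^2$, and the adjoints correspond to the reversed rates
$p(-\cdot)$ (cf. \cite{Liggett}, \cite{Saada}, \cite{S}). We write
$\Pr_\rho$ and $E_\rho$ for the law and expectation of $(x(t),\zeta(t))$
started from $Q_\rho$, and $\<\cdot,\cdot\>_\rho$ and $\|\cdot\|_0$ for the
inner product and norm of $L^2(Q_\rho)$. Let
$$v=(1-\rho)m,\qquad w=(1-2\rho)m,\qquad \delta=\frac1{6d+7}.$$
Then $E_\rho[x(t)]=vt$. Let $\Gamma(t)$ be the covariance matrix of $x(t)$,
so that $V(t)$ is its trace. Unless stated otherwise, $c$ and $C$ are
positive constants which depend only on $d,p,\rho$ and may change from line
to line. The ordered model mentioned above is excluded by the condition
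\begin{equation}\label{H}
d\geq2,\quad\mbox{or}\quad d=1\mbox{ and $p$ is not nearest-neighbor}.
\end{equation}

\begin{theorem}\label{main}
Assume \eqref{H} and $m\neq0$. There is a positive definite matrix $D$,
given by \eqref{GK} below, with the following properties.

{\rm (i)} Under $\Pr_\rho$, the processes
$N^{-1/2}(x(Nt)-vNt)$, $t\geq0$, converge weakly in the Skorokhod
topology, as $N\to\infty$, to a Brownian motion $W$ with covariance $D$. At
each fixed $t$, all moments converge.

{\rm (ii)} For some $\epsilon>0$, one can construct $x(\cdot)$ and $W$ on
one probability space so that $x(t)-vt-W(t)=O(t^{1/2-\epsilon})$ almost
surely as $t\to\infty$.

{\rm (iii)} There is a matrix $D'$ such that
$\Gamma(t)=tD+D'+O(e^{-ct^\delta})$. In particular, $V(t)/t$ converges to a
finite positive limit.
\end{theorem}

Together with the works cited above, this identifies the equilibrium
scaling limit of the tagged particle for every finite-range rate in every
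dimension.

Theorem \ref{main} comes from a mixing bound. For an interval
$I\subset[0,\infty)$ and $\ell\geq1$, let $\G_\ell(I)$ be the
$\sigma$-field generated by $x(r)-x(r')$ and $\zeta_z(r)$, for $r,r'\in I$
and $0<|z|\leq\ell$.

\begin{theorem}\label{mixing}
Assume \eqref{H} and $m\neq0$. Let $t_*\geq0$, $t\geq1$ and
$\ell=t^{6\delta}$. Suppose $\Phi_1$ is $\G_\ell([0,t_*])$-measurable,
$\Phi_2$ is $\G_\ell([t_*+t,\infty))$-measurable, and
$|\Phi_1|,|\Phi_2|\leq1$. Then
$$\big|E_\rho[\Phi_1\Phi_2]-E_\rho[\Phi_1]E_\rho[\Phi_2]\big|
\ \leq\ Ce^{-ct^\delta}.$$
\end{theorem}

The non-degeneracy of $D$ is a consequence of the next result. It replaces
the Laplace transform bound in Theorem 1.3 of \cite{S} by a bound at each
time and in each direction.

\begin{theorem}\label{lower}
Assume \eqref{H}. There is $c_0=c_0(d,p)>0$ such that
$\xi\cdot\Gamma(t)\xi\geq c_0(1-\rho)|\xi|^2t$ for all $t\geq0$ and
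$\xi\in\R^d$.
\end{theorem}

The last result controls the spread of perturbations. Take two
configurations which differ only at the origin and are Bernoulli with
density $\rho$ elsewhere. Under the basic coupling they differ at time $t$
at exactly one site $Y(t)$, the position of the second-class particle.

\begin{theorem}\label{second}
For every $d\geq1$ and every $p$ as above, there is $c=c(d,p)>0$ such that,
for all $t>0$ and $y\in\Z^d$,
$$\Pr(Y(t)=y)\ \leq\ \exp\Big(-c\min\Big\{\frac{|y-wt|^4}{t^3},\
|y-wt|\Big\}\Big).$$
\end{theorem}

For nearest-neighbor rates in $d=1$, large deviation, moment and tail
bounds for $Y(t)$ are in \cite{SS}, \cite{BS} and \cite{LS}, the latter two
on the true scale $t^{2/3}$. For finite-range rates, see \cite{QV} for
second moment bounds in $d=1$, and \cite{Moulard} for sharp second moment
asymptotics and a central limit theorem in $d=2$ under uniaxial asymmetry.
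What we need is a rapidly decaying tail, for general $p$, on a scale which
is a power of $t$ less than one. The scale $t^{3/4}$ suffices.

We do not claim that the exponent $\delta$ is optimal. Also, as in
\cite{S}, all statements are averaged over the initial configuration.

The article is organized as follows. Section 2 contains the proof of the
lower bound and a variance formula. Section 3 collects the estimates used
in section 4 to prove Theorems \ref{mixing} and \ref{main}. Theorem
\ref{second} is proved in section 5, independently of the other results.

\section{Proof of Theorem \ref{lower} and a Variance Formula}

Let $N_j(t)$ count the jumps of the tagged particle by $j$ up to time $t$.
The martingales $M_j(t)=N_j(t)-\int_0^tp(j)(1-\zeta_j(r))dr$ are
orthogonal, $E_\rho[M_j(t)^2]=(1-\rho)p(j)t$, and
\begin{equation}\label{decomp}
x(t)-vt=M(t)+A(t),\qquad M=\sum_jjM_j,\qquad A(t)=\int_0^t\F(\zeta(r))dr,
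\end{equation}
where $\F=\sum_jjp(j)(\rho-\zeta_j)$. Let
$\F_\leftarrow=\sum_jjp(-j)(\rho-\zeta_j)$ be the corresponding function
for the reversed rates.

We will use time reversal in its standard form. Under $\Pr_\rho$, the
right-continuous version of $(x(t-r)-x(t),\zeta(t-r))$, $0\leq r\leq t$, is
the process with rates $p(-\cdot)$ started from $Q_\rho$.

Call $\{x,y\}$ a bond if $s(y-x)>0$. Condition \eqref{H} enters only
through the next lemma.

\begin{lemma}\label{path}
Under \eqref{H}, any distinct $z,z'\neq0$ are joined by a self-avoiding
path of at most $C|z-z'|$ bonds which avoids the origin.
\end{lemma}

{\it Proof.} By irreducibility there is a self-avoiding path of such a
length in $\Z^d$. Suppose it visits $i,0,j$ in succession. If $j\neq-i$,
replace this piece by $i,\,i+j,\,j$. If $j=-i$, then \eqref{H} and
irreducibility give $k\neq\pm i$ with $s(k)>0$, and we use
$i,\,i+k,\,k,\,k-i,\,-i$. Finally, erase loops. \qed

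{\it Proof of Theorem \ref{lower}.} As in \cite{KV}, non-degeneracy comes
from a path around the tagged particle. We use such a path to build a
martingale orthogonal to $A(t)$.

Fix $j$ with $p(j)>0$ and a path $j=z_0,z_1,\ldots,z_n=-j$ as in Lemma
\ref{path}. Order the pair $\{z_{i-1},z_i\}$ as $(x_i,y_i)$ so that
$p_i:=p(y_i-x_i)>0$. Put $\epsilon_i=1$ if $x_i=z_{i-1}$, and
$\epsilon_i=-1$ otherwise. Let $J_i(t)$ count the jumps of untagged
particles from $x_i$ to $y_i$ in the reference frame. Then
$$Z(t)=\frac{N_j(t)}{p(j)}+\sum_{i=1}^n\epsilon_i\frac{J_i(t)}{p_i}
-\int_0^t\phi(\zeta(r))dr,\qquad
\phi=1-\zeta_j+\sum_{i=1}^n\epsilon_i\zeta_{x_i}(1-\zeta_{y_i}),$$
is a martingale. Distinct counting processes have no common jumps, so
$$E_\rho[Z(t)^2]\leq C(d,p)(1-\rho)t,\qquad
E_\rho[Z(t)M(t)]=(1-\rho)tj.$$

Now reverse time at $t$. A tagged jump by $j$ becomes a jump by $-j$, which
has rate $p(j)(1-\zeta_{-j})$ in the reversed process. A jump from $x_i$ to
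$y_i$ becomes a jump from $y_i$ to $x_i$, which has rate
$p_i\zeta_{y_i}(1-\zeta_{x_i})$. The counting terms of $Z(t)$ are therefore
compensated, in the reversed process, by the time integral of
$$\phi^*=1-\zeta_{-j}+\sum_i\epsilon_i\zeta_{y_i}(1-\zeta_{x_i}).$$
But $\phi-\phi^*=\zeta_{-j}-\zeta_j+\sum_i(\zeta_{z_{i-1}}-\zeta_{z_i})=0$.
So $Z(t)$ is also the terminal value of a martingale of the reversed
process which starts at zero. Hence $E_\rho[Z(t)\,|\,\zeta(t)]=0$ for every
$t$, and
$$E_\rho[Z(t)A(t)]=\int_0^tE_\rho[Z(r)\F(\zeta(r))]dr=0.$$
By \eqref{decomp},
$E_\rho[Z(t)\,\xi\cdot(x(t)-vt)]=(1-\rho)t\,\xi\cdot j$. The Schwarz
inequality gives
$\xi\cdot\Gamma(t)\xi\geq(1-\rho)(\xi\cdot j)^2t/C(d,p)$. The theorem
follows because the support of $p$ spans $\R^d$. \qed

The next formula is the directional form of an identity in section 2 of
\cite{S}, which goes back to De Masi and Ferrari \cite{DF}.

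\begin{lemma}\label{varformula}
Let $k_\xi(r)=\<\xi\cdot\F_\leftarrow,\T_r(\xi\cdot\F)\>_\rho$. Then
$$\xi\cdot\Gamma(t)\xi=(1-\rho)t\sum_j(\xi\cdot j)^2p(j)
-2\int_0^t(t-r)k_\xi(r)dr.$$
\end{lemma}

{\it Proof.} Let $X(t)=\xi\cdot(x(t)-vt)$. By \eqref{decomp} and the
martingale property,
$$E_\rho[X(t)^2]=E_\rho[(\xi\cdot M(t))^2]
+2\int_0^tE_\rho[X(u)\,\xi\cdot\F(\zeta(u))]du.$$
Reverse time at $u$ and apply \eqref{decomp} to the reversed process. Its
martingale is orthogonal to functions of its initial state. So the
integrand equals
$-\int_0^u\<\xi\cdot\F,\T_r^*(\xi\cdot\F_\leftarrow)\>_\rho dr
=-\int_0^uk_\xi(r)dr$. \qed

\section{Preliminaries for the Mixing Bound}

In this section and the next, we assume \eqref{H} and $m\neq0$.

\subsection{Duality and Dirichlet Form Bounds}

Let $\beta=\sqrt{\rho(1-\rho)}$, $\psi_z=(\zeta_z-\rho)/\beta$ and
$\Psi_B=\prod_{z\in B}\psi_z$. The functions $\Psi_B$, for finite
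$B\subset\Z^d\setminus\{0\}$, form an orthonormal basis of $L^2(Q_\rho)$.
Write $f=\sum_B\f(B)\Psi_B$. We measure the influence of the site $z$ on
$f$ by
\begin{equation}\label{influence}
I_z(f)=\Big(\sum_{B\ni z}\f(B)^2\Big)^{1/2}
=\beta\,\big\|f|_{\zeta_z=1}-f|_{\zeta_z=0}\big\|_0.
\end{equation}
This is a seminorm bounded by $\|f\|_0$. Let $\Pi_\ell$ be conditional
expectation given $\{\zeta_z:|z|\leq\ell\}$. It keeps exactly the terms of
$f$ for which $B$ lies in the ball of radius $\ell$.

The environment part of the Dirichlet form is
$$\E(f)=\frac12\sum_{\{x,y\}\not\ni0}s(y-x)\|\nabla_{x,y}f\|_0^2.$$
The tagged jumps contribute a non-negative term, so
$\E(f)\leq\<f,-\L f\>_\rho$ for local $f$. By the core property and Fatou's
lemma, this holds on the domain of $\L$. Differentiating $\|\T_rf\|_0^2$,
we obtain
\begin{equation}\label{energy}
\int_0^\infty\E(\T_rf)dr\leq\frac12\|f\|_0^2
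\end{equation}
on the domain, and then for all $f\in L^2(Q_\rho)$ by density and Fatou's
lemma.

\begin{lemma}\label{poincare}
Let $\ell\geq1$ and $0<|z_*|\leq2\ell$. For mean-zero $f\in L^2(Q_\rho)$,
$$\|\Pi_\ell f\|_0^2\leq C\ell^d\big[\ell\,\E(f)+I_{z_*}(f)^2\big].$$
\end{lemma}

{\it Proof.} Exchanging $x$ and $y$ permutes the basis, so
$I_x(f)=I_y(f+\nabla_{x,y}f)\leq I_y(f)+\|\nabla_{x,y}f\|_0$. For
$0<|z|\leq\ell$, add these inequalities along the path from $z$ to $z_*$
given by Lemma \ref{path}. The Schwarz inequality yields
$I_z(f)\leq I_{z_*}(f)+C(\ell\,\E(f))^{1/2}$. As $\f(\emptyset)=0$, we have
$\|\Pi_\ell f\|_0^2\leq\sum_{0<|z|\leq\ell}I_z(f)^2$, and the lemma
follows. \qed

\subsection{A Tail Bound for the Tagged Particle}

\begin{lemma}\label{tail}
For $t,q\geq0$,
$$\Pr_\rho(|x(t)-vt|\geq q)\leq
C\exp\Big(-c\min\Big\{\frac{q^2}{(1+t)^{3/2}},\,q\Big\}\Big).$$
\end{lemma}

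{\it Proof.} Fix $j$ with $p(j)>0$. By \eqref{decomp} and the exponential
Chebyshev inequality, it is enough to show
\begin{equation}\label{mgf}
E_\rho[e^{\lambda X}]\leq\exp(C\lambda^2(1+t)^{3/2}),\qquad|\lambda|\leq1,
\end{equation}
for $X=M_j(t)$ and for $X=\int_0^t(\zeta_j(r)-\rho)dr$. In the first case,
the exponential martingale of $N_j$ gives the bound
$\exp((e^\lambda-1-\lambda)p(j)t)$, which suffices.

In the second case, take an integer $n\geq1$ and write
$\zeta_j-\rho=U_1+U_2$, where
$$U_1=\frac1n\sum_{k=1}^n(\zeta_{kj}-\rho),\qquad
U_2=\sum_{k=1}^{n-1}\Big(1-\frac kn\Big)(\zeta_{kj}-\zeta_{(k+1)j}).$$
Let $\lambda\in\R$. By Jensen's inequality, stationarity and Hoeffding's
lemma,
$$E_\rho\Big[\exp\Big(\lambda\int_0^tU_1(\zeta(r))dr\Big)\Big]
\leq E_\rho[e^{\lambda tU_1}]\leq e^{\lambda^2t^2/(8n)}.$$
Next, the change of variables $\zeta\to\zeta^{x,y}$ shows that
$|\<\zeta_x-\zeta_y,f^2\>_\rho|\leq\|f\|_0\|\nabla_{x,y}f\|_0$. Hence, for
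local $f$,
$$\<f,(\L+\lambda U_2)f\>_\rho\leq-\E(f)+C|\lambda|(n\E(f))^{1/2}\|f\|_0
\leq C\lambda^2n\|f\|_0^2.$$
So the semigroup generated by $\L+\lambda U_2$ has norm at most
$e^{C\lambda^2nt}$. By the Feynman--Kac formula (cf. appendix 1 of
\cite{KL}), the same quantity bounds
$E_\rho[\exp(\lambda\int_0^tU_2(\zeta(r))dr)]$. The Schwarz inequality and
the choice $n=\lceil\sqrt{1+t}\,\rceil$ now give \eqref{mgf}. \qed

\subsection{Localization of the Future and the Past}

Let $\U_\ell$ be the class of functions
$f(\zeta)=E[\Phi\,|\,\zeta(0)=\zeta]$, where $\Phi$ is
$\G_\ell([0,\infty))$-measurable and $|\Phi|\leq1$. This class increases
with $\ell$, and contains every function of $\{\zeta_z:|z|\leq\ell\}$
bounded by $1$. Shifting $\Phi$ in time shows that
$\T_t\U_\ell\subset\U_\ell$. Let $\U_\ell^*$ be the same class for the
reversed rates, so that $\T_t^*\U_\ell^*\subset\U_\ell^*$. Put
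$$\ell^+=\ell+\ell^{5/6}.$$

\begin{proposition}\label{local}
Let $\ell\geq R$ and $|z|\geq\ell^+$. If $f\in\U_\ell$ and
$z\cdot m\leq0$, or if $f\in\U_\ell^*$ and $z\cdot m\geq0$, then
$$I_z(f)\leq C\exp(-c|z|^{1/6}).$$
\end{proposition}

{\it Proof.} Reversing the rates changes $m$ to $-m$, so we need only treat
the first case. Take two configurations with a tagged particle at the
origin, the first empty at $z$ and the second occupied at $z$, which are
equal and Bernoulli elsewhere. Run them under the basic coupling. Let
$Y^z(t)$ be the site where they differ, let $x(t)$ be the tagged position
in the first system, and set
$$\sigma=\inf\{t\geq0:|Y^z(t)-x(t)|\leq\ell\}.$$
As $\ell\geq R$, on $\{\sigma=\infty\}$ the two tagged particles make the
same jumps, and always see the same configuration within distance $\ell$.
So $\Phi$ takes the same value in both systems on this event. By
\eqref{influence} and Jensen's inequality,
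$$I_z(f)^2\leq4\beta^2\,\Pr(\sigma<\infty).$$

The clocks which can move $Y^z$ or $x$ have total rate at most
$3\sum_jp(j)$. By the strong Markov property, given $\sigma<\infty$, both
stay put for one more unit of time with probability at least $c$. Therefore
\begin{equation}\label{hit}
\Pr(\sigma<\infty)\leq C\int_0^\infty\Pr(|Y^z(t)-x(t)|\leq\ell)\,dt.
\end{equation}

Fix $t>0$ and let $u=|z-\rho mt|$. Since $z\cdot m\leq0$, we have
$u^2\geq|z|^2+\rho^2|m|^2t^2$. As $m\neq0$, it follows that
$$u\geq\ell^+,\qquad u\geq c(|z|+t),\qquad 1+t\leq Cu.$$
Considering the cases $u\leq2\ell$ and $u>2\ell$ separately, we also get
$u-\ell\geq(u/2)^{5/6}$. Since $w-v=-\rho m$,
$$Y^z(t)-x(t)=(z-\rho mt)+[Y^z(t)-z-wt]-[x(t)-vt].$$
Thus, if $|Y^z(t)-x(t)|\leq\ell$, one of the two square brackets has norm
at least $q=\frac12(u/2)^{5/6}$.

The first system has law $\Pr_\rho$ conditioned on $\zeta_z(0)=0$, an event
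of probability $1-\rho$. Lemma \ref{tail} therefore gives
$$\Pr(|x(t)-vt|\geq q)\leq C\exp(-cu^{1/6}).$$
Similarly, $Y^z(t)-z$ has the law of $Y(t)$ conditioned on the site $-z$
being occupied initially, an event of probability $\rho$. If
$|y-wt|\geq q$, then $t\leq Cu\leq C|y-wt|^{6/5}$. So Theorem \ref{second}
gives
$$\Pr(|Y^z(t)-z-wt|\geq q)\leq
\frac1\rho\sum_{y:|y-wt|\geq q}e^{-c|y-wt|^{2/5}}\leq C\exp(-cu^{1/3}).$$
The integrand in \eqref{hit} is hence at most $C\exp(-c(|z|+t)^{1/6})$.
Integrating in $t$ completes the proof. \qed

\subsection{Combining the Bounds}

\begin{proposition}\label{combined}
There is a constant $C_1=C_1(d,p,\rho)$ such that, for $\ell\geq R$,
mean-zero $f\in\U_\ell$, and $g\in\U_\ell^*$,
\begin{align}
|\<g,f-\Pi_{\ell^+}f\>_\rho|&\leq C\exp(-c\ell^{1/6}),\label{cut}\\
\|\Pi_{\ell^+}f\|_0^2&\leq C_1\ell^{d+1}\E(f)+C\exp(-c\ell^{1/6}).
\label{contract}
\end{align}
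\end{proposition}

{\it Proof.} Expanding in the basis, we have
$$|\<g,f-\Pi_{\ell^+}f\>_\rho|
\leq\sum_{|z|>\ell^+}\sum_{B\ni z}|\f(B)\g(B)|
\leq\sum_{|z|>\ell^+}I_z(f)I_z(g).$$
For each $z$, Proposition \ref{local} bounds one of the two factors, and
the other is at most $1$. This gives \eqref{cut}.

For \eqref{contract}, let $z_*=\pm\lceil\ell^+\rceil e_1$, where $e_1$ is
the first coordinate vector and the sign is chosen so that
$z_*\cdot m\leq0$. Apply Lemma \ref{poincare} with radius
$\ell^+\leq2\ell$, and bound $I_{z_*}(f)$ by Proposition \ref{local}. \qed

\section{Proofs of Theorems \ref{mixing} and \ref{main}}

{\it Proof of Theorem \ref{mixing}.} We may assume that $t$ is large, so
that $\ell=t^{6\delta}\geq R$. Replacing $\Phi_2$ by
$(\Phi_2-E_\rho[\Phi_2])/2$, we may also assume that $\Phi_2$ has mean
zero. Let
$$g(\zeta)=E_\rho[\Phi_1\,|\,\zeta(t_*)=\zeta],\qquad
f(\zeta)=E_\rho[\Phi_2\,|\,\zeta(t_*+t)=\zeta].$$
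Then $f\in\U_\ell$ has mean zero and, by time reversal, $g\in\U_\ell^*$. By
the Markov property, $E_\rho[\Phi_1\Phi_2]=\<g,\T_tf\>_\rho$.

We will alternately run the semigroup and project onto a slightly larger
ball. Up to small errors, each round halves the norm of the function and
leaves its correlation with $g$ unchanged.

\vskip .2cm
{\it Step 1.} We first choose the scales. Let
$$K=\max\{2,\,2^{d+2}C_1\},\qquad\tau=K\ell^{d+1},\qquad
n=\lfloor\ell^{1/6}/K\rfloor.$$
Then $n\tau\leq\ell^{d+7/6}=t$. Put $\ell_0=\ell$ and
$\ell_{k+1}=\ell_k^+$. By induction,
$\ell\leq\ell_k\leq\ell+2k\ell^{5/6}\leq2\ell$ for $k\leq n$.

\vskip .2cm
{\it Step 2.} We define mean-zero functions $f_k\in\U_{\ell_k}$ for
$0\leq k\leq n$, starting from $f_0=f$. Given $f_k$, use \eqref{energy} to
choose $r_k\in[0,\tau]$ with
$\E(\T_{r_k}f_k)\leq\|f_k\|_0^2/(2\tau)$, and set
$$f_{k+1}=\Pi_{\ell_{k+1}}\T_{r_k}f_k.$$
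This function has mean zero, is bounded by $1$, and depends only on the
sites within distance $\ell_{k+1}$. So it belongs to $\U_{\ell_{k+1}}$.

As $\T_{r_k}f_k\in\U_{\ell_k}$, inequality \eqref{contract} and the choice
of $K$ give
$$\|f_{k+1}\|_0^2\leq\tfrac14\|f_k\|_0^2+C\exp(-c\ell^{1/6}).$$
Hence $\|f_n\|_0^2\leq4^{-n}+C\exp(-c\ell^{1/6})$.

\vskip .2cm
{\it Step 3.} Let $t_k=t-\sum_{i<k}r_i$, which is non-negative for
$k\leq n$ by Step 1. For $k<n$,
$$\<g,\T_{t_k}f_k\>_\rho-\<g,\T_{t_{k+1}}f_{k+1}\>_\rho
=\<\T^*_{t_{k+1}}g,\ \T_{r_k}f_k-\Pi_{\ell_{k+1}}\T_{r_k}f_k\>_\rho.$$
Since $\T^*_{t_{k+1}}g\in\U^*_{\ell_k}$, inequality \eqref{cut} applies to
the right side. Summing over $k$, we find
$$|\<g,\T_tf\>_\rho|\leq\|f_n\|_0+Cn\exp(-c\ell^{1/6})
\leq C\exp(-c\ell^{1/6}).$$
As $\ell^{1/6}=t^\delta$, this is the desired bound. \qed

To deduce Theorem \ref{main}, we use two classical results. Let
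$(X_n)_{n\geq1}$ be a strictly stationary, centered sequence in $\R^d$,
with partial sums $S_n$. Its strong mixing coefficient $\alpha(n)$ is the
supremum of $|\Pr(G\cap G')-\Pr(G)\Pr(G')|$ over $k\geq1$,
$G\in\sigma(X_i:i\leq k)$ and $G'\in\sigma(X_i:i\geq k+n)$. The following
is a special case of Theorem 4 of Kuelbs and Philipp \cite{KP} for (a), and
of Theorem 1 of Yokoyama \cite{Yok} for (b).

\begin{proposition}\label{classical}
Suppose $X_1$ has moments of all orders and $\alpha(n)=O(n^{-k})$ for every
$k$.

{\rm (a)} The limit $D=\lim{\rm Cov}(S_n)/n$ exists. The sequence can be
realized together with a Brownian motion $W$ of covariance $D$ so that, for
some $\epsilon>0$, $S_{\lfloor t\rfloor}-W(t)=O(t^{1/2-\epsilon})$ almost
surely.

{\rm (b)} For every $k>2$, $\sup_nE|S_n|^k/n^{k/2}<\infty$.
\end{proposition}

{\it Proof of Theorem \ref{main}.} The functions $\F$ and $\F_\leftarrow$
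are local and have mean zero. So Theorem \ref{mixing} gives
$|k_\xi(r)|\leq C|\xi|^2e^{-cr^\delta}$. Define symmetric matrices $D$ and
$D'$ by
\begin{equation}\label{GK}
\xi\cdot D\xi=(1-\rho)\sum_j(\xi\cdot j)^2p(j)-2\int_0^\infty k_\xi(r)dr
\end{equation}
and $\xi\cdot D'\xi=2\int_0^\infty rk_\xi(r)dr$. By Lemma
\ref{varformula},
$$\xi\cdot(\Gamma(t)-tD-D')\xi=-2\int_t^\infty(r-t)k_\xi(r)dr.$$
This proves (iii). By Theorem \ref{lower},
$\xi\cdot D\xi\geq c_0(1-\rho)|\xi|^2$, so $D$ is positive definite.

Now let $X_n=x(n)-x(n-1)-v$. This sequence is stationary and centered, and
Theorem \ref{mixing} gives $\alpha(n)\leq Ce^{-cn^\delta}$. The number of
tagged jumps in a unit time interval is stochastically dominated by a
Poisson variable of mean $\sum_jp(j)$. Hence $X_1$ has all moments and, by
the Borel--Cantelli lemma,
$$\sup_{n\leq t\leq n+1}|x(t)-x(n)|=O(\log n)\quad\mbox{almost surely}.$$
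Apply Proposition \ref{classical}(a), whose matrix is our $D$ by (iii), and
then sample the path $x(\cdot)$ from its conditional law given $(X_n)$.
This proves (ii).

By (ii), $N^{-1/2}\sup_{t\leq NT}|x(t)-vt-W(t)|\to0$ almost surely for each
$T$. Brownian scaling then gives the weak convergence in (i). Proposition
\ref{classical}(b) supplies the uniform integrability needed for the
convergence of moments. \qed

\section{Proof of Theorem \ref{second}}

We now work in the fixed frame. In this section $\<\cdot,\cdot\>$ is the
inner product of $L^2(P_\rho)$, $\psi_x=(\eta_x-\rho)/\beta$, and the basis
functions $\Psi_B$ are indexed by all finite $B\subset\Z^d$. Constants
depend only on $d$ and $p$. By the basic coupling and translation
invariance,
\begin{equation}\label{twopoint}
\begin{split}
\Pr(Y(t)=y)&=E[\eta_y(t)\,|\,\eta_0(0)=1]-E[\eta_y(t)\,|\,\eta_0(0)=0]\\
&=\<T_t\psi_y,\psi_0\>=\<T_t\psi_0,\psi_{-y}\>.
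\end{split}
\end{equation}

We estimate $T_t\psi_0$ in an exponentially weighted norm, in the spirit of
Combes and Thomas \cite{CT} and Davies \cite{Davies}. The point is the
choice of weight. On the coefficient of $\Psi_B$, it depends only on the
height
$$H(B)=\max\{x_1:x\in B\},\qquad B\neq\emptyset,$$
where $x_1$ is the first coordinate of $x$. Only moves at a highest point
of $B$ change this weight. As a result, the estimates do not deteriorate
with the degree $|B|$.

\subsection{The Generator on Coefficients}

List each bond once, as an ordered pair $(x,y)$ with $x_1\leq y_1$. Let
$\sum'$ denote the sum over triples $(B,x,y)$, where $(x,y)$ is a listed
bond and $B$ is a finite set, possibly empty, containing neither $x$ nor
$y$. Inside such a sum we abbreviate $s=s(y-x)$, $a=a(y-x)$ and
$$\f_x=\f(B\cup\{x\}),\qquad\f_y=\f(B\cup\{y\}),\qquad
\f_{xy}=\f(B\cup\{x,y\}).$$
The next lemma is a form of the duality relations of \cite{LY} and
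\cite{SVY}.

\begin{lemma}\label{dual}
For local $f$ and $g$,
\begin{align*}
\<g,Lf\>={\sum}'\Big\{&-s(\f_x-\f_y)(\g_x-\g_y)
-(1-2\rho)a(\f_x-\f_y)(\g_x+\g_y)\\
&+2\beta a\big[(\f_x-\f_y)\g_{xy}-\f_{xy}(\g_x-\g_y)\big]\Big\}.
\end{align*}
\end{lemma}

{\it Proof.} The generator $L$ is the sum over listed bonds of
$[s+a(\eta_x-\eta_y)]\nabla_{x,y}$. Also,
\begin{align*}
\nabla_{x,y}f&=-\sum_{B\not\ni x,y}(\f_x-\f_y)(\psi_x-\psi_y)\Psi_B,\\
(\eta_x-\eta_y)(\psi_x-\psi_y)
&=2\beta+(1-2\rho)(\psi_x+\psi_y)-2\beta\psi_x\psi_y.
\end{align*}
These identities give the stated formula, except that the term containing
$\f_{xy}$ appears as $-2\beta\sum'a(\f_x-\f_y)\g(B)$. Since $a$ is odd and
$\sum_ya(y-x)=0$, this expression equals
$$-2\beta\sum_B\sum_{x,y\notin B}a(y-x)\f(B\cup\{x\})\g(B)
=2\beta\sum_B\sum_{x\notin B,\,y\in B}a(y-x)\f(B\cup\{x\})\g(B).$$
Renaming $B\setminus\{y\}$ as $B$ turns the right side into
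$2\beta\sum'a\,\f_{xy}(\g_y-\g_x)$, as required. \qed

\subsection{Crowded Sets}

Call a non-empty finite set $A$ crowded if at least two of its points have
first coordinate at least $H(A)-R$. For a finitely supported function $\h$
on non-empty finite sets, put
$$\|\h\|^2=\sum_A\h(A)^2,\qquad
\mathfrak D(\h)={\sum}'s(\h_x-\h_y)^2,\qquad
\mathfrak K(\h)=\sum_{A\ {\rm crowded}}\h(A)^2.$$
A highest point can always move further up without obstruction. For this
reason, a slowly varying $\h$ has little mass on crowded sets.

\begin{lemma}\label{crowded}
For every integer $n\geq1$,
$$\mathfrak K(\h)\leq C\big[n^{-1}\|\h\|^2+n\,\mathfrak D(\h)\big].$$
\end{lemma}

{\it Proof.} By irreducibility, there is $j$ with $s(j)>0$ and $j_1\geq1$.
For each crowded $A$, choose $y\in A$ with $y_1=H(A)$, and let
$$A_k=(A\setminus\{y\})\cup\{y+kj\},\qquad k\geq0.$$
For $k\geq1$, the point $y+kj$ is the unique highest point of $A_k$. As $A$
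is crowded, the difference between the two largest first coordinates in
$A_k$ lies in $[kj_1,kj_1+R]$. So the set $A_k$ leaves at most $R+1$
possible values of $k$, and $A_k$ and $k$ together determine $A$. Thus the
map $(A,k)\mapsto A_k$, for $k\geq1$, is at most $(R+1)$-to-one.

Moreover, $A_{k-1}$ is obtained from $A_k$ by moving its highest point by
$-j$. With $A$ ranging over crowded sets, it follows that
\begin{align*}
\sum_A\sum_{k\geq1}\h(A_k)^2&\leq(R+1)\|\h\|^2,\\
\sum_A\sum_{k\geq1}(\h(A_k)-\h(A_{k-1}))^2
&\leq\frac{R+1}{s(j)}\,\mathfrak D(\h).
\end{align*}
On the other hand, telescoping from $A_0=A$ to $A_k$, using the Schwarz
inequality, and averaging over $1\leq k\leq n$, we get
$$\h(A)^2\leq\frac2n\sum_{k=1}^n\h(A_k)^2
+2n\sum_{k=1}^n(\h(A_k)-\h(A_{k-1}))^2.$$
Summing over crowded $A$ finishes the proof. \qed

\subsection{The Weighted Estimate}

\begin{proposition}\label{weighted}
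There is $C_2=C_2(d,p)$ with the following property. Let $0<\theta\leq1$
and let $f$ be local with mean zero. For $A\neq\emptyset$, put
$\h(A)=e^{\theta H(A)}\f(A)$ and $\g(A)=e^{2\theta H(A)}\f(A)$, and let
$g=\sum_{A\neq\emptyset}\g(A)\Psi_A$. Then
$$\<g,Lf\>\leq(-\theta w_1+C_2\theta^{4/3})\|\h\|^2.$$
\end{proposition}

{\it Proof.} For a triple $(B,x,y)$, let
$\Delta=H(B\cup\{y\})-H(B\cup\{x\})$. As $x_1\leq y_1$, we have
$0\leq\Delta\leq R$ and $H(B\cup\{x,y\})=H(B\cup\{y\})$. Direct
substitution gives
\begin{align*}
(\f_x-\f_y)(\g_x-\g_y)
&=(\h_x-\h_y)^2-2(\cosh(\theta\Delta)-1)\h_x\h_y,\\
(\f_x-\f_y)(\g_x+\g_y)&=\h_x^2-\h_y^2+2\sinh(\theta\Delta)\h_x\h_y,\\
(\f_x-\f_y)\g_{xy}-\f_{xy}(\g_x-\g_y)&=2\sinh(\theta\Delta)\h_x\h_{xy}.
\end{align*}
Because $\sum_ya(y-x)=0$ and $\sum_{x,y\in A}a(y-x)=0$, we also have
$${\sum}'a(\h_x^2-\h_y^2)=\sum_A\h(A)^2\sum_{x\in A,\,y\notin A}a(y-x)=0.$$
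Let $\sum''$ denote the sum over triples with $\Delta>0$. Lemma \ref{dual}
now reads
\begin{equation}\label{flux}
\begin{split}
\<g,Lf\>=-\mathfrak D(\h)+{\sum}''\h_x\Big\{&2s(\cosh(\theta\Delta)-1)\h_y
-2(1-2\rho)a\sinh(\theta\Delta)\h_y\\
&+4\beta a\sinh(\theta\Delta)\h_{xy}\Big\}.
\end{split}
\end{equation}

When $\Delta>0$, the point $y$ is the unique highest point of both
$B\cup\{y\}$ and $B\cup\{x,y\}$. So either of these sets determines the
triple up to a bounded number of choices of $x$. In addition,
$B\cup\{x,y\}$ is crowded. Hence
$${\sum}''\h_y^2\leq C\|\h\|^2,\qquad
{\sum}''\h_{xy}^2\leq C\mathfrak K(\h),\qquad
{\sum}''(\h_x-\h_y)^2\leq C\mathfrak D(\h).$$
Note also that $\mathfrak K(\h)\leq\|\h\|^2$. By the Schwarz inequality, we
may therefore replace the factor $\h_x$ in \eqref{flux} by $\h_y$ at a cost
of at most $C\theta\|\h\|\mathfrak D(\h)^{1/2}$.

After this replacement, the first term in braces contributes at most
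$C\theta^2\|\h\|^2$, and the third at most
$C\theta\|\h\|\mathfrak K(\h)^{1/2}$. Up to an error $C\theta^2\|\h\|^2$,
the second contributes
\begin{equation}\label{transport}
-2(1-2\rho)\theta\sum_Ab(A)\h(A)^2,
\end{equation}
where $b(A)$ is the sum of $a\Delta$ over the triples with $\Delta>0$ and
$B\cup\{y\}=A$. We always have $|b(A)|\leq C$.

Suppose $A$ is not crowded, and let $y$ be its highest point. All other
points of $A$ have first coordinate less than $y_1-R$. So every $x$ with
$s(y-x)>0$ and $x_1<y_1$ lies outside $A$, and gives a triple with
$\Delta=y_1-x_1$. Thus
$$b(A)=\sum_{j:\,j_1>0}j_1a(j)=\frac{m_1}2.$$
It follows that \eqref{transport} is at most
$-\theta w_1\|\h\|^2+C\theta\mathfrak K(\h)$.

Collecting terms and using Lemma \ref{crowded}, we obtain for each
$n\geq1$ that
\begin{align*}
\<g,Lf\>+\theta w_1\|\h\|^2
&\leq-\mathfrak D(\h)+C\theta\|\h\|
\big[\theta\|\h\|+\mathfrak D(\h)^{1/2}+\mathfrak K(\h)^{1/2}\big]\\
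&\leq-\mathfrak D(\h)+C\theta n^{1/2}\|\h\|\mathfrak D(\h)^{1/2}
+C(\theta^2+\theta n^{-1/2})\|\h\|^2\\
&\leq C(\theta^2n+\theta n^{-1/2})\|\h\|^2.
\end{align*}
The choice $n=\lceil\theta^{-2/3}\rceil$ gives the result. \qed

{\it Proof of Theorem \ref{second}.} Let $\Pi_n$ now denote conditional
expectation under $P_\rho$ given $\{\eta_x:|x|\leq n\}$, and let
$L_n=\Pi_nL\Pi_n$. These finite-rank operators satisfy
$\<f,L_nf\>\leq0$. For local $f$, we have $L_nf=Lf$ once $n$ is large. As
local functions are a core, the Trotter--Kato theorem (Theorem 1.6.1 of
\cite{EK}) shows that
$$f_n(t):=e^{tL_n}\psi_0\ \longrightarrow\ T_t\psi_0\quad
\mbox{in }L^2(P_\rho).$$

The function $f_n(t)$ has mean zero and lies in the range of $\Pi_n$. Let
$\h_n(t)$ and $g_n(t)$ be associated to it as in Proposition
\ref{weighted}. Then $g_n(t)$ is also in the range of $\Pi_n$, so
$$\frac d{dt}\|\h_n\|^2=2\<g_n,L_nf_n\>=2\<g_n,Lf_n\>
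\leq2(-\theta w_1+C_2\theta^{4/3})\|\h_n\|^2.$$
Since $\|\h_n(0)\|=1$, looking at the single coefficient indexed by
$\{-y\}$ gives
$$e^{-\theta y_1}\<f_n(t),\psi_{-y}\>\leq\|\h_n(t)\|
\leq\exp(-\theta w_1t+C_2\theta^{4/3}t).$$
Letting $n\to\infty$ and using \eqref{twopoint}, we find
$$\Pr(Y(t)=y)\leq\exp\big(\theta(y_1-w_1t)+C_2\theta^{4/3}t\big).$$

The argument applies equally after permuting or reflecting the coordinates.
Let $q=\max_i|y_i-w_it|$. Enlarging $C_2$ if necessary, we conclude that
$$\Pr(Y(t)=y)\leq\exp(-\theta q+C_2\theta^{4/3}t),\qquad0<\theta\leq1.$$
For $q>0$, take $\theta=\min\{1,(q/(2C_2t))^3\}$. The exponent is then at
most $-\theta q/2$. As $q\geq|y-wt|/\sqrt d$, the theorem follows. \qed

\end{document}
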